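\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{expls}[thm]{Examples}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\wt}{wt}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\rr}{\mathfrak r}
\newcommand{\kk}{\mathbf k}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
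\newcommand{\db}{\bar\partial}
\newcommand{\lat}{\mathrm{lat}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Rtr}{\RR_{\mathrm{tr}}}
\newcommand{\Ranexp}{\RR_{\mathrm{an,exp}}}

\title[Transition maps of planar vector fields]{An o-minimal structure for the transition maps of all planar subanalytic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an o-minimal expansion of $\Ranexp$ that defines the transition maps and transition times of every globally subanalytic family of planar vector fields, along trajectories making a bounded number of turns. The maps are definable jointly in the initial condition and the parameter, and nothing is assumed about the singularities. This proves Speissegger's o-minimality conjecture. It follows that the number of critical periods of a polynomial vector field is bounded in terms of its degree, and that the fields of given degree with a given number of limit cycles form a set with finitely many connected components.
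\end{abstract}

\maketitle

\section*{Introduction}

Our aim is to show that the transition maps of planar vector fields, with their dependence on parameters, generate an o-minimal expansion of the real field. The same structure defines the time that a trajectory takes to make such a transition.

The question comes from Hilbert's 16th problem. \'Ecalle \cite{E} and Ilyashenko \cite{I} obtained the finiteness of the number of limit cycles of a polynomial vector field by showing that certain compositions of transition maps do not oscillate; see Yeung \cite{Y} for a difficulty in the second proof. O-minimality is a form of non-oscillation that is automatically uniform in parameters. Kaiser, Rolin and Speissegger \cite{KRS} established it for non-resonant hyperbolic singularities. The Ilyashenko algebras of Galal, Kaiser and Speissegger \cite{GKS} are the first step of a program to treat all hyperbolic singularities, a case also studied by Mourtada \cite{M}. Behind this program is the conjecture, stated by Speissegger in \cite{S}, that the parametric transition maps of all limit periodic sets of all polynomial vector fields are definable in one o-minimal structure. This includes unfoldings of saddle-nodes, of degenerate singular points and of curves of singular points.

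The best known consequence of the conjecture is a bound for the number of limit cycles in terms of the degree. A recent manuscript of OpenAI \cite{O} proves this bound by a direct counting argument, and Gulkanov \cite{Gu} has applied that work to the Hilbert--Arnold problem. We prove the conjecture itself, and we extend it from trajectories to their time parametrization. The following summarizes Theorem \ref{def_thm}, Corollaries \ref{cycles} and \ref{bounds} and Example \ref{adm_expl}.

\begin{mainthm}
There is an o-minimal expansion $\Rtr$ of $\Ranexp$, defining the almost regular germs, in which the following are definable for every globally subanalytic family of planar vector fields:
\begin{enumerate}
\item for each $N$, the flow along the trajectories that consist of at most $N$ graphs over the coordinate axes;
\item the family of all periodic orbits, and their periods.
\end{enumerate}
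In particular, for polynomial fields of degree at most $d$, the numbers of limit cycles and of critical periods are bounded in terms of $d$, and the fields for which these numbers take given values form a set with finitely many connected components.
\end{mainthm}

Bounding the critical periods is the analogue of Hilbert's problem for the period function. See Chicone and Dumortier \cite{CD} for a finiteness theorem for individual fields, Gasull \cite{Ga} for a survey, and Mar\'in and Villadelprat \cite{MV} for the difficulties that arise already in degree two.

Our proof owes its plan to \cite{O}. From there come the hierarchy of scales with exact logarithmic relations, the complex paths along which the scales are moved, the trees of expansions on nested domains together with the precision required of them, the separation theorem, and the strategy of proving finiteness of isolated solutions for model passages obtained by subanalytic preparation. The Phragm\'en--Lindel\"of arguments go back to Ilyashenko's theory of cochains \cite{I}. We use no result of \cite{O}, since we need a different class of functions, and we prove everything required about this class.

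What we add is the treatment of integrals along trajectories and the passage to o-minimality, which rests on a theorem of Lion \cite{L}. Three devices keep the proof short. Bounded variables are complexified only in a thin wedge. Elimination is done by weighted blowings-up, with an invariant modeled on that of Abramovich, Temkin and W{\l}odarczyk \cite{ATW}. The poles caused by resonances are absorbed by an argument of Levinson's type \cite{Le}. We state the results precisely in Section \ref{results} and describe the proof in Section \ref{outline}.

\section{Main definitions and results}\label{results}

``Subanalytic'' means globally subanalytic, and ``definable'' means definable with parameters in the structure $\Rtr$ constructed in Section \ref{finite_sec}. We use the basic theory of o-minimal structures \cite{D} freely.

\begin{df}
A \textbf{subanalytic family} is a subanalytic map $\xi:\Omega\to\RR^2$, with $\Omega\subseteq\RR^n\times\RR^2$, such that each fiber $\Omega_\mu$ is open and each $\xi_\mu$ is $C^1$. We write $\varphi^t_\mu$ for the flow of $\xi_\mu$. A compact piece of trajectory is a \textbf{graph} if one of the two components of $\xi_\mu$ has no zero on it. We let $\Omega(N)$ be the set of all $(\mu,p,t)$, with $t\ge0$, such that the trajectory of $p$ over $[0,t]$ is a concatenation of at most $N$ graphs.
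\end{df}

\begin{thm}[Definability]\label{def_thm}
The structure $\Rtr$ is o-minimal. Let $\xi$ be a subanalytic family, and let $h:\Omega\to\RR$ be subanalytic and continuous on each fiber. Then, for each $N$, the set $\Omega(N)$ is definable, and so is the map
\[(\mu,p,t)\mapsto\Big(\varphi^t_\mu(p),\ \int_0^t h_\mu(\varphi^r_\mu(p))\,dr\Big)\]
on this set.
\end{thm}

\begin{expls}\label{turns}
(1) A bound on $N$ is necessary, as the flow of a linear center shows.

(2) Consider any analytic unfolding of a saddle or a saddle-node, in coordinates diagonalizing the linear part. Near the singular point, the derivative of $\xi_1^2-\xi_2^2$ along $\xi$ has a fixed sign where $|\xi_1|=|\xi_2|\ne0$. So $N=2$ covers all local transitions.

(3) For any subanalytic family, a single $N$ covers all simple trajectory arcs that meet each connected transversal at most once. Indeed, off the singular set, the boundary of $\{|\xi_1|>|\xi_2|\}$ is a union of a bounded number of points and of connected curves, each everywhere transverse or everywhere tangent to $\xi_\mu$. These cut such an arc into a bounded number of graphs. By the Jordan curve theorem, this applies to one turn of every periodic orbit. Thus Theorem \ref{def_thm} covers all transitions used in \cite{S} to describe the cycles near a limit periodic set.
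\end{expls}

\begin{cor}\label{cycles}
For a subanalytic family, the set of $(\mu,p)$ such that $p$ lies on a periodic orbit of $\xi_\mu$ is definable. So are the family of these orbits, their periods, and the integrals of $h\,dt$ over them.
\end{cor}

\begin{proof}
Take $N$ as in Example \ref{turns}(3). The period of $p$ is the least $t>0$ such that $(\mu,p,t)\in\Omega(N)$ and $\varphi_\mu^t(p)=p$.
\end{proof}

A \textbf{critical period} of an analytic vector field is an orbit in an annulus of periodic orbits that is an isolated critical point of the period function.

\begin{cor}\label{bounds}
In a subanalytic family of analytic vector fields, the numbers of limit cycles and of critical periods are bounded. The set of parameters for which they take given values is definable, and so has finitely many connected components.
\end{cor}

\begin{proof}
Both kinds of orbits form definable families by Corollary \ref{cycles}, and each field has at most countably many of them. Choose the lexicographically least point on each. This gives a definable family of countable sets. By o-minimality, they are finite and of bounded cardinality.
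\end{proof}

The corollary applies to the polynomial fields of degree at most $d$. By stereographic projection, it also bounds the limit cycles in compact analytic families on the sphere, as predicted by Roussarie's finite cyclicity conjecture \cite{R}.

\subsection*{Conventions}
We fix a $(2^{\aleph_0})^+$-saturated nonstandard extension $\RR^*$ of $\RR$. Both for functions and for elements of $\RR^*$, we write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, and $f\asymp g$ for $f\preceq g\preceq f$. In estimates, $c,C,N$ are positive real constants that may change from line to line. When an estimate is asserted for all derivatives, order zero is included and the constants may depend on the derivative.

\section{Outline of proof}\label{outline}

By Lion's theorem, o-minimality follows if square systems of equations have finitely many nonsingular solutions. So we must show that a nonstandard solution $p$ is never isolated. We write the coordinates of $p$ in terms of scales $z_1\succ\dots\succ z_m\succ1$ and infinitesimal variables $Y$, and we let the scales depend on a complex parameter $\sigma$ (Section \ref{scales_sec}). As $\im\sigma$ grows, the arguments of $z_1,z_2,\dots$ reach $\pi/2$ one after the other. This defines nested domains $D_1\subseteq D_2\subseteq\cdots$, which play the role of the standard power domains of \cite{GKS}.

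To see why the edges of these domains matter, take $P(z)=\int_0^1e^{-xz}b(x)\,dx$ with $b$ analytic on a large disc. Its formal expansion has the shape $A(z)+B(z)e^{-z}$, where $A$ and $B$ are divergent series in $1/z$. They determine functions only up to errors $e^{-c|z|}$. Near the imaginary axis, however, such errors are smaller than any given power of $|e^{-z}|$. We therefore require an expansion in $e^{-z_1}$ only at the upper edge of $D_1$. Its coefficients live beyond that edge, are holomorphic up to small errors, and have expansions in $e^{-z_2}$ at the edge of $D_2$, and so on. The Separation Theorem (Section \ref{exp_sec}) says that a real function of this kind is zero or has a leading term.

In Section \ref{finite_sec} we solve equations for the variables $Y$ until the given system vanishes identically. The parameter $\sigma$ survives, so $p$ is not isolated. Sections \ref{hyp_sec} and \ref{slow_sec} show that two kinds of model passages have the required expansions. Section \ref{red_sec} reduces every subanalytic equation to these models.

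\section{Scales and their domains}\label{scales_sec}

The \textbf{leading index} of a nonzero real linear form $\ell(z_1,\dots,z_m)$ is the least index occurring in it, and $\ell$ is \textbf{positive} if the corresponding coefficient is positive. A \textbf{monomial} is a function $e^{-\ell}$; it is \textbf{small} if $\ell$ is positive. Two positive infinite numbers lie in the same \textbf{exponential class} if each is below an iterated exponential of the other.

\begin{df}
A \textbf{scale system} consists of \textbf{scales} $z_1,\dots,z_m$, a tuple $Y$ of \textbf{small variables}, and a partition of $\{1,\dots,m\}$ into intervals called \textbf{blocks}. Each block consists of one or more \textbf{dependent} indices followed by one or more \textbf{free} indices. For each dependent $j$ we are given a relation
\begin{equation}\label{rel}
\log z_j=\ell_j(z_{j+1},\dots,z_m)+h_j(Y).
\end{equation}
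Here $h_j$ is a real analytic germ at $0$, the form $\ell_j$ is positive with leading index in the block of $j$, and $\ell_j-\ell_{j'}$ is positive for dependent $j<j'$. The \textbf{dimension} is the number of free scales and small variables.

A \textbf{position} assigns positive infinite values to the free scales such that
\begin{itemize}
\item[(P1)] $z_j\succ z_{j'}$ for free $j<j'$, and free scales of different blocks lie in different exponential classes;
\item[(P2)] if $k$ is the last dependent index of a block and $l$ is the leading index of $\ell_k$, then $\log z_l\succ\log\log z_{k+1}$.
\end{itemize}
A \textbf{pointed} system has a \textbf{base point}: an infinitesimal value of $Y$, and a position in which each block lies in one exponential class. It \textbf{linearizes} $x\in\RR^*$ if $x$ is the base value of a function $\ell(z)+h(Y)$, where $\ell$ is a linear form in dependent scales and $h$ is analytic at $0$.
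\end{df}

A pointed system \textbf{refines} another one if two conditions hold. It contains the old scales, small variables and relations, with the same base values. And if its free scales keep their base values while its small variables range over a small standard box, the old free scales remain a position.

\begin{lemma}\label{refine}
For a pointed system and $x\in\RR^*$, there is a refinement that linearizes $x$ and whose dimension is larger by one. If $x$ is infinite, we may start from the empty system.
\end{lemma}

\begin{proof}
Subtracting real multiples of $z_1,z_2,\dots$ in turn, write $x=\ell(z)+r$, where $r$ is finite or is not $\asymp$ any scale. If $r$ is finite, add a small variable for its infinitesimal part. Otherwise add $|r|$ as a free scale.

Given a free scale $t$, we can apply the same procedure to $\log t$ and declare $t$ dependent. This preserves the dimension, does not increase the number $d$ of free scales, and can only create a scale $\preceq\log t$. We treat the exponential classes from the top down, and in each class we repeatedly apply this step to the largest free scale. The smallest scale of a class is always free, so there are at most $d$ classes.

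Within $d$ steps, the largest free scale $t$ of the class is replaced by one that is $\preceq\log t$. So eventually the dependent scales of the class precede the free ones, and any prescribed scales are dependent. In one of the next $d$ steps, $\log\log$ of the largest free scale drops by an infinite factor. We stop there, and (P2) holds because $z_l\asymp\log z_k$.

We prescribe that the scales occurring in $x$, the old scales, and the leading scales of their relations all become dependent. Each old condition (P2) is then equivalent to a comparison of two new scales. Such comparisons persist when $Y$ varies, by Lemma \ref{geom}(1) below, and so do the exponential classes.
\end{proof}

\subsection*{Paths}
Fix a scale system, and write $\sigma=s+\ii\tau$. For free $j$ we set
\[\log z_j=A_je^\sigma+\Gamma(\sigma).\]
Here $\Gamma=0$ in the last block. In any other block, $\Gamma$ is the $2m$-fold exponential of the first free scale of the next block. The real parameters $A$ satisfy $A_j\ge1$, $A_j\ge A_{j+1}+1$ within a block, and $A_l\ge\log A_{k+1}$ for $k,l$ as in (P2). Then (P2) holds along these paths as $s\to\infty$.

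Every position is attained for some nonstandard $A$ and infinite real $\sigma=s$. To see this, choose $s$ with $e^{2s}$ below the finitely many infinite numbers $\log z_j$, $\log(z_j/z_{j'})$ and $\log z_l/\log\log z_{k+1}$, and solve for $A$.

For a tuple of variables $y$ and a small $\delta>0$, let
\[\Pi=\{(\sigma,y):\ s\text{ large},\ 0\le\tau\le1/s,\ |\re y|\le\delta,\ |\im y|\le\delta\tau\}.\]
Its \textbf{real points} are those with $\tau=0$, and a function is \textbf{real} if it takes real values there. Functions on $\Pi$ may depend on $A$. \emph{All estimates are for $s\to\infty$, uniformly in $A$ and in the other variables.}

Let $Y(\sigma,y)$ be real and smooth, with values near $0$ and all derivatives bounded. Then \eqref{rel} defines all the scales on $\Pi$. We put $z_{m+1}=1$ and
\[w_j=\log z_j,\qquad\rho_j=w_j-w_{j+1},\qquad\theta_j=\im w_j.\]
A superscript $0$ denotes evaluation at the real point $(s,\re y)$. We set $W_j=(\partial_sw_j)^0$ and $R_j=W_j-W_{j+1}$.

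\begin{lemma}\label{geom}
Let $i\le j\le m$.
\begin{enumerate}
\item $\rho_j^0\succeq e^s$ and $\rho_j^0/2\le R_j\le(\rho_j^0)^2$. At real points, the second derivatives of $\rho_j$ are $o(R_j^2)$.
\item Within distance $O(1/W_i)$ of a real point, $d\rho_j=R_j\big(d\sigma+o(|d\sigma|+|dy|)\big)$, where $R_j$ is taken at that point.
\item Where $\tau W_i\preceq1$, we have $|z_j|\sim z_j^0$, $\theta_j\sim\tau W_j$ and $\theta_j-\theta_{j+1}\sim\tau R_j$, and all derivatives of $w_j$ are $O(|w_j|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a real function $\rho$ \emph{steady} if $e^s\preceq\rho$ and $0<\rho\le(1+o(1))\partial_s\rho$ at real points, and if the following hold within distance $O(1/\partial_s\rho)$ of each real point: $\rho$ satisfies the formula in (2), and all its derivatives are $O(\rho\log^N\rho)$.

The functions $Ae^\sigma$ with $A\ge1$ are steady, and so are sums and exponentials of steady functions. A steady $\rho$ remains steady if we add a real function with bounded derivatives, or a real multiple of a steady $\tilde\rho$ with $\tilde\rho\prec\rho$ and $\partial_s\tilde\rho\prec\partial_s\rho$.

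Suppose $\rho_{j+1},\dots,\rho_m$ are steady. Then so is every positive linear form in $z_{j+1},\dots,z_m$. Hence $\rho_j$ is steady if $j$ and $j+1$ are dependent. If only $j$ is dependent, (P2) shows that all powers of $w_{j+1}$ are $o(\ell_j)$. If only $j+1$ is dependent, they are $o(\Gamma)$. In the remaining case, $\rho_j=Ae^\sigma$ with $A\ge1$. So all $\rho_j$ are steady. This gives (1) and (2), and (3) follows by integrating (2).
\end{proof}

\subsection*{Domains}
We define the \textbf{domains}, their \textbf{edges} and the \textbf{bands} by
\begin{gather*}
D_i=\{\tau W_i\le2,\ \theta_i\le\tfrac\pi2-\tau e^{-\delta s}\},\qquad S_i(\eps)=D_i\cap\{\theta_i\ge\tfrac\pi2-\eps\tau\},\\
B_1=D_1,\qquad B_i=D_i\cap\{\tau W_{i-1}\ge1-\delta\}\quad(i>1),
\end{gather*}
where $0<\eps\le1$ and $D_{m+1}=\Pi$. Growth and errors are measured by
\[\beta_i=\frac{\re z_i}{(\theta_i+W_i/W_{i-1})^{1/2}},\qquad\omega_i=\frac{Z_i\cos\theta_{i+1}}{R_i}.\]
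Here $\beta_1=\re z_1$ and $\beta_{m+1}=1$, while $Z_i=|z_i|$ for dependent $i$ and $Z_i=z_i^0$ for free $i$.

\begin{lemma}\label{gauges}
\begin{enumerate}
\item $D_i\subseteq D_{i+1}$, $S_i(1)\subseteq B_{i+1}$ and $D_i\cap S_{i+1}(1)=\emptyset$.
\item On $D_i$ we have $\re z_i\ge e^{2\rho_i^0/3}\re z_{i+1}$, $\re z_i\succeq|z_i|^{2/3}$ and
\[\beta_{i+1}\prec\re z_i\preceq\beta_i\prec\omega_{i-1}.\]
\item $\re z_i\preceq\eps\omega_i$ on $S_i(\eps)$, and $\re z_i\succeq\eps\omega_i$ on $D_i\setminus S_i(\eps)$, with constants independent of $\eps$.
\item If $j<i\le m$, $j$ is dependent and $\ell_j$ involves only $z_i,\dots,z_m$, then $z_j\succeq\omega_{i-1}$ on $D_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{geom}(3) gives (1), and also
\begin{equation}\label{cos}
\cos\theta_{i+1}\asymp\cos\theta_i+\tau R_i\succeq R_i/W_i\quad\text{on }D_i.
\end{equation}
Hence $\omega_i/\re z_i\asymp1/R_i+\tau/\cos\theta_i$, which gives (3). Also $\cos\theta_{i+1}/\cos\theta_i\preceq e^sR_i\preceq(\rho_i^0)^3$, and $W_i/W_{i+1}\preceq(\rho_i^0)^2$ for $i<m$. This gives (2), except for the last estimate.

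For that one it suffices to show $\log(Z_{i-1}/|z_i|)\ge c(\rho_{i-1}^0)^{2/3}$. This is clear if $i-1$ is free. Otherwise $\rho_{i-1}$ is a positive linear form with leading term $az_l$, $l\ge i$, up to a term that is $o(|z_l|^{1/2})$ by (P2). So $\re\rho_{i-1}\sim a\re z_l$, as needed.

In (4), the index $i-1$ lies in the block of $j$. If it is dependent, $\re(\ell_j-\ell_{i-1})\ge0$ by (2). If it is free, $\re\ell_j\succ w_{i-1}^0$ by (2) and (P2). In both cases $z_j\succeq Z_{i-1}$.
\end{proof}

\section{Asymptotic expansions and the Separation Theorem}\label{exp_sec}

Solving an equation for a small variable will produce a different function on each domain. So let $y$ be a subtuple of $Y$, and let $Y^{(1)},\dots,Y^{(m+1)}$ be maps on $\Pi$ as above whose $y$-components equal $y$. We assume that $Y^{(m+1)}$ is an analytic germ in $y$ alone, vanishing at $0$, and that $Y^{(i)}-Y^{(m+1)}\to0$ with all derivatives. A superscript $(i)$ means that a function of $(z,Y)$ is evaluated using $Y^{(i)}$. Without a superscript, $z_i$, $D_i$, $S_i$, $B_i$, $\beta_i$ and $\omega_{i-1}$ refer to $Y^{(i)}$.

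\begin{df}
At level $i\le m$, a function is \textbf{moderate} if it is $O(e^{N\beta_i})$ for some $N$. It is \textbf{negligible} if it is $O(e^{-c\omega_{i-1}})$ for some $c$; for $i=1$, this means zero. An \textbf{$i$-function} is a smooth function $f$, on $D_i$ or $B_i$, such that all derivatives of $f$ are moderate and all derivatives of $\db f$ are negligible. We write $f\equiv_ig$ if all derivatives of $f-g$ are $O(e^{-c\re z_i})$ on $D_i$.

Let $\A_{m+1}$ be the ring of complex-valued analytic functions of $y$ on the real box $|y|<\delta$. For $i\le m$, let $\A_i$ be the set of $i$-functions $f$ on $B_i$ that have an \textbf{expansion} $\sum f_\nu e^{-\nu z_i}$ with $f_\nu\in\A_{i+1}$. This means that, for every $N$, only finitely many of the real exponents $\nu$ are at most $N$, and there is $\eps>0$ such that
\[f-\sum_{\nu\le N}f_\nu e^{-\nu z_i}\preceq e^{-N\re z_i}\quad\text{on }S_i(\eps).\]
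If there are no negative exponents, we say that $f$ has \textbf{principal part} $f_0$.
\end{df}

One value of $\delta$ must serve for $f$ and all its iterated coefficients. The estimates are required on the sets defined by each smaller value, so that arbitrarily small losses of domain cost nothing. We may also decrease $\delta$ finitely many times.

\begin{df}
The maps $Y^{(i)}$ form a \textbf{frame} with \textbf{coordinates} $y$ if, for each $i\le m$:
\begin{itemize}
\item[(F1)] $Y^{(i)}$ is an $i$-function on $D_i$, and $Y^{(i)}\equiv_iY^{(i+1)}$;
\item[(F2)] for each monomial $\mm$ in $z_{i+1},\dots,z_m$, the function $\mm^{(i)}$ has principal part $\mm^{(i+1)}$; and $\partial_yz_i$ has an expansion without negative exponents.
\end{itemize}
\end{df}

By (F1), $z_j^{(i)}\equiv_iz_j^{(i+1)}$ for $j\ge i$. So Lemma \ref{gauges} remains valid under the present convention.

\begin{expl}\label{explicit}
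The \textbf{initial frame} has $y=Y=Y^{(i)}$. In it, we call a function \textbf{explicit} if it has the form $\mm F(\mm_1,\dots,\mm_r,Y)$, where $F$ is analytic, $\mm$ is a monomial and the $\mm_j$ are small monomials. An explicit function whose monomials involve only $z_i,\dots,z_m$ lies in $\A_i$: expand $F$ in those $\mm_j$ that involve $z_i$. Dependent scales are explicit, so (F2) holds. If $\ell$ is a form in dependent scales with leading index $j$, then $\ell+h(Y)$ and its reciprocal are explicit, with monomials in $z_{j+1},\dots,z_m$.
\end{expl}

We fix a frame for the rest of this section.

\begin{lemma}\label{calculus}
$\A_i$ is a ring containing the monomials in $z_i,\dots,z_m$. It is closed under $\partial_y$, and expansions may be differentiated termwise.
\end{lemma}

\begin{proof}
Only differentiation needs an argument. The Cauchy--Pompeiu formula on a polydisc of radius $r\le1$ gives, at its center,
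\begin{equation}\label{CP}
|\partial^\alpha F|\le Cr^{-|\alpha|}\big(\sup|F|+\|\db F\|_{C^{|\alpha|+1}}\big).
\end{equation}
On the edges we may take $r=1/|z_i|$, with arbitrarily small losses in $\delta$ and $\eps$. By Lemma \ref{gauges}(3), a function that is negligible at level $i+1$ is $O(e^{-N\re z_i})$ on $S_i(\eps)$ once $\eps$ is small. So we can apply \eqref{CP} to the remainders and use (F2).
\end{proof}

\subsection*{Two Phragm\'en--Lindel\"of principles}
Every point $(\sigma_*,y_*)$ of $D_i$ lies on a \textbf{test curve}
\[y=y_0+y_1\eps_1\tanh\big((\sigma-s_*)/\eps_1\big),\]
where $y_0,y_1$ are real and $\eps_1$ is a small constant. These curves stay in $\Pi$, up to an arbitrarily small loss in $\delta$. We restrict real functions to a test curve and extend them to $\tau<0$ by reflection. If $U$ is a bounded open set in $\{s>0,\ |\tau|<1\}$, and $G$ is continuous on $\bar U$ and locally Lipschitz in $U$ with $|\db G|\le e^{-s}$, then
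\begin{equation}\label{MP}
\sup\nolimits_U|G|\le\sup\nolimits_{\partial U}|G|+C.
\end{equation}
Indeed, $G$ becomes holomorphic after subtracting the bounded Cauchy transform of $\db G$.

\begin{prop}\label{PL1}
Let $F$ be a real $i$-function on $D_i$. If $F$ is moderate at level $i+1$ on some $S_i(\eps)$, then it is moderate at level $i+1$ on $D_i$.
\end{prop}

\begin{proof}
We first show that $\log|F|\le C\re z_i$. Near a real point $s_1$, put $u=W_i(\sigma-s_1)$. On the square $|\re u|,|\im u|\le1$ we have $\log|F|\le M|\im u|^{-1/2}$, with $M\asymp z_i(s_1)$. Apply \eqref{MP} to
\[F\exp\big(-2M(1-u)^{-1/2}-2M(1+u)^{-1/2}\big).\]
This is at most $1$ on the vertical sides and at most $e^M$ on the horizontal ones. So $\log|F|\le CM$ for $\re u=0$. Where $\tau W_i\ge1$, we have $\beta_i\asymp\re z_i$ anyway.

Next let $Q=z_{i+1}(\partial_sw_i/\partial_sw_{i+1})^{1/2}$, computed at level $i$, or $Q=1$ if $i=m$. The quotient has argument $o(R_i/W_i)$ by Lemma \ref{geom}(2). So $\re Q\asymp\beta_{i+1}$ on $D_i$, by \eqref{cos}. Let $\sigma_*\notin S_i(\eps)$ be given, put $s_0=s_*-3$, and consider
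\[G=F\exp\big(-NQ-Nz_i(s_0)^{3/2}z_i^{-1/2}-\gamma z_ie^{\eps\sigma/2}\big)\]
on $\{s_0<s<s_1,\ |\theta_i|<\pi/2-\eps|\tau|\}$, where $0<\gamma<1$. All three terms in the exponent have negative real part, and $\db G$ is negligible.

For large $N$, the first term makes $G$ bounded on the upper and lower sides, and the second does so on $s=s_0$. Since $\re(z_ie^{\eps\sigma/2})\succeq e^{\eps s/2}\re z_i$, the third does so on $s=s_1$, once $s_1$ is large in terms of $\gamma$. Finally, $|z_i(\sigma_*)|\ge z_i(s_0)^3$ by Lemma \ref{geom}(1). Apply \eqref{MP} and let $\gamma\to0$.
\end{proof}

\begin{prop}\label{PL2}
Let $f$ be a real $i$-function on $D_i$ such that $f\preceq e^{-N\re z_i}$ for every $N$. If $i=1$, then $f=0$ at real points with large $s$. If $i>1$, then $f\preceq e^{-c\omega_{i-1}}$ on $D_{i-1}$.
\end{prop}

\begin{proof}
On a test curve, put $\zeta=z_ie^{-1/\sigma}$. By Lemma \ref{geom}(2), we may use $\zeta$ as a coordinate. Since $\arg\zeta=\theta_i+\tau/|\sigma|^2$, the far part of the half-plane $\re\zeta\ge0$ lies in $D_i$ and its reflection, and there $\re\zeta\le\re z_i$. For $i=1$, apply the maximum principle to $fe^{M(\zeta-\zeta_0)}$ on $\re\zeta>\zeta_0$ and let $M\to\infty$.

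Let $i>1$, write $\omega=\omega_{i-1}$, and mark by $*$ the values at a given point of $D_{i-1}$. There $\re\zeta\sim\re z_i$, by \eqref{cos}. We shall find a rational function $\Phi(\zeta)$ and a region $U\ni\zeta_*$ in the half-plane such that, uniformly,
\begin{equation}\label{barrier}
\re\Phi=0\text{ on }\partial U,\qquad\re\Phi\preceq\omega\text{ and }\Phi'\preceq\omega^C\text{ on }U,\qquad\re\Phi_*\ge c\omega_*.
\end{equation}
Moreover, $\Phi=M\zeta+O(1)$ at infinity for some real $M$, not uniformly. Then $fe^{c\Phi}$ tends to $0$ at infinity in $U$, by hypothesis. For small $c$ it is therefore uniformly bounded, by \eqref{MP}, which proves the proposition.

Call $i-1$ \emph{distant} if it is dependent, and either $i$ is free or $\ell_{i-1},\ell_i$ have different leading indices. Let $\kappa=(W_{i-1}/W_i)_*$. In the distant case $\kappa\to\infty$. If $i-1$ is dependent but not distant, $\kappa$ is bounded; fix $\kappa_0\ge100$ above this bound. Whenever $i-1$ is not distant, Lemma \ref{geom} gives
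\[\omega\asymp G(s)\re z_i,\qquad\text{where }G=e^{\rho_{i-1}}/R_{i-1}\text{ and }(\log G)'\ge R_{i-1}/2\]
along the real part of the curve.

\emph{Case 1: $\kappa\le\kappa_0$.} Take $\zeta_0=|\zeta_*|/2$, $\Phi=G(s_*)(\zeta-\zeta_0^2/\zeta)$ and $U=\{\re\zeta>0,\ |\zeta|>\zeta_0\}$. On $U$ we have $s\ge s_*-1/W_i(s_*)$, so $G(s)\succeq G(s_*)$. This gives \eqref{barrier}.

In the other two cases, take
\[\zeta_0=(1-10/\kappa)|\zeta_*|,\qquad u=\zeta/\zeta_0-1,\qquad\Phi=\frac{\omega_*\kappa^2u^2}{1+u/u_1},\]
and $U=\{\re u>0,\ \re\Phi>0\}$, with $u_1\ge1$ to be chosen. Since $\arg\zeta_*\le2/\kappa$, the first and last conditions of \eqref{barrier} hold. Note that $\kappa\preceq\omega_*$, and that $|\arg u|<\pi/3$ on $U\cap\{|u|\le u_1\}$.

\emph{Case 2: $\kappa>\kappa_0$ and $i-1$ is free.} Take $u_1=1$, put $r=\min(|u|,1)$, and let $s_0$ correspond to $\zeta_0$. On $U$ we have $W_i(s_0)(s-s_0)\ge cr$. As $R_{i-1}$ is asymptotic to an increasing function, $G(s)\succeq G(s_*)e^{c\kappa r}$. On the other hand, $\re\Phi\preceq G(s_*)(\kappa r)^2\re\zeta$. This gives \eqref{barrier}.

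\emph{Case 3: $i-1$ is distant.} Let $az_l$ be the leading term of $\ell_{i-1}$, so that $dw_{i-1}\sim az_l\,dw_l$. Along a ray $\arg u=\phi\in[0,\pi/3]$, the argument of $dw_{i-1}$ is $\theta_l+\phi-\theta_i+o(1)$, which lies in $[-o(1),\pi/3+o(1)]$. Hence
\[d\log|z_{i-1}|\ge c\,(W_{i-1}/W_i)\,|d\log\zeta|.\]
The factor $W_{i-1}/W_i$ is large everywhere, and is $\succeq\kappa$ for $|u|\le1$. Meanwhile, $\log R_{i-1}$ varies by $O(1+\log(1+|u|))$. So $\omega\succeq\omega_*(1+\kappa|u|)^3$ in this sector. The rest of $U$ lies in $|u|>u_1$. Since $\re z_l\succ\log|z_i|$ on $D_i$, we have $\omega\ge|z_i|^3$ there. So \eqref{barrier} holds once $u_1$ is large.
\end{proof}

A \textbf{chain} is a sequence $g^{(i)},\dots,g^{(m+1)}$ with the following properties. Its last term is a real element of $\A_{m+1}$. For $j\le m$, the term $g^{(j)}$ is a real $j$-function on $D_j$, it belongs to $\A_j$ with principal part $g^{(j+1)}$, and $g^{(j)}\equiv_jg^{(j+1)}$.

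\begin{thm}[Separation]\label{sep}
Let $f$ be a real $i$-function on $D_i$ that belongs to $\A_i$. Either the conclusion of Proposition \ref{PL2} holds, or $f=\mm^{(i)}g^{(i)}$ for a monomial $\mm$ in $z_i,\dots,z_m$ and a chain with $g^{(m+1)}\ne0$.
\end{thm}

\begin{proof}
We use descending induction on $i$. By Lemma \ref{gauges}(3), we may delete from the expansion of $f$ every coefficient that is $O(e^{-c\omega_i})$ on some edge. If no term remains, Proposition \ref{PL1} applies to each $fe^{Nz_i}$, and then Proposition \ref{PL2} applies to $f$.

Otherwise let $\nu$ be the least remaining exponent, and put $F=fe^{\nu z_i}$. On some $S_i(\eps)$, all derivatives of $F-f_\nu$ are $O(e^{-c\re z_i})$, by \eqref{CP}. By Proposition \ref{PL1}, all derivatives of $F$ are moderate at level $i+1$ on $D_i$.

Suppose $i=m$, and let $f_\nu^\dagger(y)=\overline{f_\nu(\bar y)}$. Proposition \ref{PL1}, applied to $e^{cz_m}(F-f_\nu)(F-f_\nu^\dagger)$, shows that $|F-f_\nu|^2\to0$ at real points. So $f_\nu$ is real. Applying the proposition to $e^{cz_m}\partial^\alpha(F-f_\nu)$ gives $F\equiv_mf_\nu$, as required.

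Suppose $i<m$. Let $\chi$ be a cutoff function of $(\pi/2-\theta_i)/\tau$, equal to $1$ on $D_i\setminus S_i(\eps/2)$, and to $0$ on $S_i(\eps/4)$ and outside $D_i$. Its derivatives are bounded by powers of $|z_i|$. By Lemma \ref{gauges}(2,3),
\[\tilde f=\chi F+(1-\chi)f_\nu\]
is a real $(i+1)$-function on $D_{i+1}$, and $F\equiv_i\tilde f$. It equals $f_\nu$ on $S_{i+1}(1)$, so it lies in $\A_{i+1}$. It also equals $f_\nu$ on $S_i(\eps/4)$, so it is not $O(e^{-c\omega_i})$ on $D_i$. By induction, $\tilde f=\mm^{(i+1)}g^{(i+1)}$. By (F1) and (F2), the function $g^{(i)}=F/\mm^{(i)}$ extends this chain.
\end{proof}

Thus, at real points, a real $f\in\A_1$ is either zero or of the form
\begin{equation}\label{lead}
f=\mm\cdot(c(y)+o(1)),
\end{equation}
where $c\ne0$ is analytic and the error tends to $0$ with all derivatives. If $f$ is bounded, its limit $\bar f(y)$ as $s\to\infty$ is its \textbf{reduction}.

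\section{The Finiteness Theorem}\label{finite_sec}

\subsection*{Implicit functions}

\begin{prop}\label{hensel}
Consider a frame with coordinates $(y',y_k)$ and a bounded real $g\in\A_1$ such that $\bar g(0)=0$ and $\partial_k\bar g(0)\ne0$. There is a frame with coordinates $y'$ whose real points, for large $s$ and small $y$, are the old real points at which $g=0$. The old $\A_1$ restricts into the new $\A_1$.
\end{prop}

\begin{proof}
By Theorem \ref{sep}, $g$ begins a chain. We extend its terms to $\Pi$ by the formula $\bar g+\sum_{j\ge i}\chi_j(g^{(j)}-g^{(j+1)})$. Here $\chi_j$ is a cutoff supported in $D_j$, equal to $1$ on the $D_j$ of a smaller $\delta$, with derivatives bounded by powers of $|z_j|$. Then $g^{(i)}-\bar g\to0$ on $\Pi$, with all derivatives.

For small $\delta$, and $y'$ in a wedge with much smaller $\delta$, the map $y_k\mapsto y_k-g^{(i)}/\partial_k\bar g(0)$ is a contraction of the rectangle $|\re y_k|\le\delta$, $|\im y_k|\le\delta\tau$. The bound on the imaginary part is preserved because $g^{(i)}$ is real and its $\sigma$-derivatives tend to $0$. Let $\phi_i(\sigma,y')$ be the fixed point, and put $\Phi_i=(\sigma,y',\phi_i)$. The new frame is $Y^{(i)}\circ\Phi_i$.

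Its scales are the $z^{(i)}\circ\Phi_i$. By Lemma \ref{geom}(2), $\Phi_i$ maps the new $D_i$, $B_i$ and $S_i(\eps)$ into the old ones, and it changes $\beta_i$ and $\omega_{i-1}$ by bounded factors. (Note that $R_{i-1}$ is asymptotic to a function of $s$ alone or to some $az_l^0W_l$ with $l\ge i$.) Implicit differentiation shows that $\phi_i$ is an $i$-function with bounded derivatives, that $\phi_i-\phi_{m+1}\to0$ with all derivatives, and that $\phi_i\equiv_i\phi_{i+1}$. This gives (F1). Also, $1/\partial_kg^{(i)}$ lies in the old $\A_i$, by Lemma \ref{calculus}, descending induction and the geometric series.

We show by descending induction that $f\circ\Phi_i$ lies in the new $\A_i$ whenever $f$ lies in the old one. Put $\Delta=\phi_i-\phi_{i+1}$ and $E=e^{-z_i}\circ\Phi_i$. Antiholomorphic derivatives of the coefficients $f_\nu$ are negligible at level $i+1$. So Taylor's formula gives, to any order on a sufficiently thin edge,
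\begin{equation}\label{taylor}
f\circ\Phi_i\sim\sum_{\nu,n}\frac{(\partial_k^nf_\nu)\circ\Phi_{i+1}}{n!}\,E^\nu\Delta^n.
\end{equation}
For $f=g^{(i)}$, the left side and the constant term vanish, and the coefficient of $\Delta$ is invertible in the new $\A_{i+1}$. Solving by iteration gives an expansion of $\Delta$ in positive powers of $E$. Substituting it into \eqref{taylor} proves the claim. All coefficients are polynomials in functions defined with one value of $\delta$.

Principal parts are pulled back to principal parts. Hence (F2) follows, because the new $\partial_{y'}$ acts as $\partial_{y'}-(\partial_{y'}g^{(i)}/\partial_kg^{(i)})\partial_k$, up to negligible terms.
\end{proof}

\begin{df}
Let $P$ be real analytic on an open set $U\subseteq\RR^n$, and let $p\in U^*$. We call $P$ \textbf{admissible at $p$} if there is a finite set $\Xi\subseteq\RR^*$ with the following property. Whenever a pointed system linearizes $\Xi$, and linearizes $p$ by a tuple $x(z,Y)$, the function $P(x)$ is defined at real points and extends to an element of $\A_1$ in the initial frame.
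\end{df}

Partial derivatives of $P$ are then admissible at $p$: add new small variables to the components of $x$, apply Lemma \ref{calculus}, and set the new variables equal to $0$.

\begin{expl}\label{adm_expl}
The exponential function is admissible everywhere. An analytic function is admissible at every point infinitely close to a standard point of its domain.

An almost regular germ is holomorphic on a standard quadratic domain and has there an asymptotic expansion $\sum p_\nu(x)e^{-\nu x}$, with polynomials $p_\nu$. It is admissible at every positive infinite point. Indeed, if $i$ is the leading index of $x=\ell+h$, then $\re x\succeq|x|^{2/3}$ on $D_i$. This gives an expansion at level $i$. At the earlier levels, the expansion consists of one term.
\end{expl}

A \textbf{basic system at $p$} is a finite system of equations, each polynomial in the variables and in functions of tuples of these variables that are admissible at the corresponding values.

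\begin{thm}[Finiteness]\label{finite}
If $p$ is a nonstandard solution of a basic system at $p$, then $p$ is not an isolated solution.
\end{thm}

\subsection*{Charts}
We fix such a system. After adding a variable $1/(x_1-c)$, with $x_1$ a nonstandard coordinate and $c$ its standard part, we may assume that some coordinate of $p$ is infinite. By Lemma \ref{refine}, there is a pointed system linearizing $p$ and all relevant sets $\Xi$. We only consider its iterated refinements, and we also write $p$ for their base points.

The \textbf{ambient} functions form the ring generated by the monomials, the real analytic germs in $Y$, and the functions $(\partial^\alpha P)(x)$, for $P$ occurring in the system. This ring is closed under $\partial_Y$ and is contained in $\A_1$. A \textbf{chart} is a frame obtained from the initial frame by applying Proposition \ref{hensel} successively to ambient functions $g_1,\dots,g_r$ that vanish at $p$. Its \textbf{dimension} is that of the system minus $r$. Every solution of these equations that consists of a position and a small $Y$ is a real point of the chart. In particular, $p$ is one.

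The same equations define a chart in any refinement, with the same reductions. Indeed, suppose this holds for $g_1,\dots,g_{j-1}$. Real points of the new chart over the base position give real points of the old chart. So $g_j$ is infinitely close to its old reduction on a standard box. By \eqref{lead}, it is bounded on the new chart and has this reduction.

A bounded quotient $u/v$ of ambient functions, with $\bar v(0)\ne0$, becomes ambient after we add a small variable $Y'$ and an equation $v\cdot(Y'+\text{const})=u$. So, without changing the dimension, we may treat as ambient the $y$-derivatives of ambient functions, and the analytic functions of bounded ones. If the reductions of bounded ambient functions $u_1,\dots,u_k$ form a coordinate system, we may also make the $u_j$ the coordinates: add variables $Y_j'$ and solve $Y_j'=u_j$ for the old coordinates.

\subsection*{An invariant}
Let $c\ne0$ be an analytic germ in $y=(y_1,\dots,y_k)$ with $c(0)=0$. Given $0<a_1\le\dots\le a_l$ and a multi-index $\alpha$, put
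\[\wt_j(\alpha)=\sum_{n\le k}\frac{\alpha_n}{a_{\min(n,j)}}\quad(j\le l),\qquad\wt(\alpha)=\sum_{n\le l}\frac{\alpha_n}{a_n}.\]
Let $I_j(c)$ be the ideal generated by the $\partial^\alpha c$ with $\wt_j(\alpha)\le1-1/a_j$. A \textbf{presentation} of $c$ is a choice of coordinates and of $a_1,\dots,a_l$ such that, for each $j\le l$:
\begin{itemize}
\item[(i)] $\wt_j(\alpha)\ge1$ for all $y^\alpha$ occurring in $c$;
\item[(ii)] $y_j\in I_j(c)$;
\item[(iii)] $\wt_j(\alpha)=1$ for some multi-index with $\alpha_j\ge1$.
\end{itemize}
It is \textbf{complete} if $\wt(\alpha)\ge1$ for all $y^\alpha$ occurring in $c$. Its \textbf{invariant} is then $(a_1,\dots,a_l,\infty)$. By (iii), the invariants of bounded length are well ordered lexicographically.

Replacing a coordinate $y_n$ with $n\ge j$ affects neither $I_j(c)$ nor condition (i) for $j$, because $y_n$ has the least weight. It follows that an incomplete presentation, including the empty one, can be extended. Let $a_{l+1}$ be the largest number for which (i) holds with $j=l+1$. Some $y^\alpha$ in $c$ then has $\wt_{l+1}(\alpha)=1$ and involves a variable of index greater than $l$, say $y_{l+1}$. We replace $y_{l+1}$ by $\partial^{\alpha-e_{l+1}}c$.

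\begin{proof}[Proof of the Finiteness Theorem]
Let $d$ be the least dimension of a chart. We claim that, on a chart of dimension $d$, every ambient function vanishing at $p$ is zero. The theorem follows: varying $s$ gives a curve of solutions through $p$, along which an infinite coordinate has nonzero derivative.

Suppose the claim fails. By \eqref{lead}, some chart of dimension $d$ carries a bounded ambient $g$ with $g(p)=0$ and $c:=\bar g\ne0$. Choose the chart, $g$ and a complete presentation of $c$ with the least possible invariant. Define $I_j(g)$ as above, in the ring of bounded ambient functions. For $j=1,\dots,l$ in turn, replace $y_j$ by an element of $I_j(g)$ with the same reduction. Then $y_j\in I_j(g)$ for all $j\le l$.

\emph{The blowing-up.} Let $C$ be the frame $y_1=\dots=y_l=0$. By the minimality of $d$, it does not contain $p$. So $r=\max_{j\le l}|y_j(p)|^{a_j}$ is a nonzero infinitesimal. For $\alpha\in\NN^l$ with $\wt(\alpha)<1$, the restriction of $\partial^\alpha g$ to $C$ is zero or equals $\mm_\alpha(c_\alpha+o(1))$, and $\mm_\alpha$ is small by completeness. Let $\nn$ be the largest of the monomials $\mm_\alpha^{1/(1-\wt\alpha)}$, or $0$ if there are none.

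In \emph{Case I}, $r\preceq\nn(p)$, and we put $\rr=\nn$. In \emph{Case II}, $r\succ\nn(p)$. We then take the least $n$ with $|y_n(p)|^{a_n}\asymp r$. By Lemma \ref{refine}, at the cost of one dimension, there is $\rr=e^{\ell+h}$ with $\rr(p)=|y_n(p)|^{a_n}$.

Let $b_j$ be the standard part of $y_j/\rr^{1/a_j}$ at $p$. For $j\le l$, add a small variable $y_j'-b_j$ and solve
\[y_j=\rr^{1/a_j}y_j'\]
for $y_j$. In Case II, we fix $y_n'=b_n=\pm1$ instead of adding this variable. In both cases, the new chart has dimension $d$.

The $y$-derivatives of $\nn^{1/a_l}$ tend to $0$. So the value of $\nn$ at the projection of a point to $C$ is $\rr(1+o(1))$ in Case I and $o(\rr)$ in Case II. Taylor's formula along $C$ now shows that $g/\rr$ tends to
\[c'=\sum_{\wt\alpha=1}\partial^\alpha c|_C\,\frac{y'^\alpha}{\alpha!}+{\sum_{\wt\alpha<1}}'c_\alpha\frac{y'^\alpha}{\alpha!}.\]
The last sum is over the $\alpha$ that realize $\nn$ in Case I, and is empty in Case II. Likewise, $\rr^{\wt\alpha-1}\partial^\alpha g\to\partial^\alpha c'$ for $\alpha\in\NN^l$. For arbitrary $\alpha$ and every $\eps>0$, we have $\partial^\alpha g\preceq\rr^{1-\wt\alpha-\eps}$.

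Divide the relation $y_j\in I_j(g)$ by $\rr^{1/a_j}$ and pass to the limit. Only terms with $\wt(\alpha)=\wt_j(\alpha)=1-1/a_j$ survive. Hence $y_j'\in I_j(c')$, and this relation only uses derivatives in variables $y_i'$ with $a_i\le a_j$.

\emph{The invariant drops.} The reduction $c''$ of $g/\rr$ is the germ of $c'$ at $y'=b$, restricted to $y_n'=b_n$ in Case II. It is nonzero, and $g/\rr$ vanishes at $p$. If $b\ne0$, let $n$ be least with $b_n\ne0$, and let $J$ be the number of $j$ with $a_j<a_n$. If $b=0$, let $J=l$. Then (ii) holds for $c''$ and all $j\le J$.

Suppose $b\ne0$. Since $y_n'\in I_n(c')$, some $\partial^\alpha c'$ with $\wt_n(\alpha)<1$ is nonzero at $b$. In Case II, $c'$ is weighted homogeneous. Euler's identity then expresses $\partial_n\partial^\gamma c'(b)$ through $\partial^\gamma c'(b)$ and the $\partial_j\partial^\gamma c'(b)$ with $j>n$, so we may assume $\alpha_n=0$. As $\wt_n=\wt_{J+1}$, condition (i) fails for $c''$ and $j=J+1$.

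If (i) fails for $c''$ and some $j\le l$, take the least such $j$. Then $(a_1,\dots,a_{j-1})$ is a presentation of $c''$, and it extends with a next entry smaller than $a_j$. Otherwise $b=0$, so we are in Case I, and $(a_1,\dots,a_l)$ is an incomplete presentation of $c''$. Either way, $c''$ has a complete presentation with a smaller invariant, a contradiction.
\end{proof}

\subsection*{The structure}
An analytic function $f(x)$ is \textbf{tame at $p$} if, near $p$, it is a component of the solution $u(x)$ of a basic system at some $(p,u^0)$ whose Jacobian with respect to $u$ is invertible there. Tameness is preserved by composition, differentiation, field operations and logarithms. We let $\Rtr$ be the expansion of the real field by all analytic functions on the spaces $\RR^n$ that are tame at every point of $(\RR^*)^n$. We use the following criterion, which builds on Wilkie's theorem of the complement \cite{W}.

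\begin{fact}[Lion \cite{L}]
For each $n$, let $\mathcal F_n$ be an algebra of analytic functions on $\RR^n$ containing the affine functions. Assume that this family is closed under partial derivatives, right composition with affine maps, and reciprocals of functions without zeros. If every map $\RR^n\to\RR^n$ with components in $\mathcal F_n$ has finitely many nonsingular zeros, then the family generates an o-minimal expansion of the real field.
\end{fact}

\begin{cor}\label{omin}
$\Rtr$ is an o-minimal expansion of $\Ranexp$. It defines every analytic function on a product $U$ of open intervals that is tame at all points of $U^*$.
\end{cor}

\begin{proof}
If a tame map had infinitely many nonsingular zeros, it would have a nonstandard one. This would give an isolated nonstandard solution of a basic system, contradicting Theorem \ref{finite}. For the rest, compose with a semialgebraic analytic diffeomorphism $\RR^n\to U$ and use Example \ref{adm_expl}.
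\end{proof}

\section{Hyperbolic passages}\label{hyp_sec}

In this section and the next, the coefficient functions are real and holomorphic on polydiscs of radius $10$. The parameters $\mu$ and the initial value $v_0$ range over $(-1,1)$.

Fix $K>1$. For $T>0$ and $\lambda_1,\dots,\lambda_n\in(1/K,K)$, let $e=(e_-,e_+)$, where the components of $e_-$ are $e^{-\lambda_jt}$ and those of $e_+$ are $e^{-\lambda_j(T-t)}$. A \textbf{hyperbolic passage} is given by
\[\dot v=-\lambda_0v+G(v,e,\mu),\qquad v(0)=v_0,\qquad I=\int_0^Te^{-\kappa t}h(v,e,\mu)\,dt.\]
Here $|\kappa|<K$, and $G$ is small in terms of $K$ and $n$. We require one of the following:
\begin{itemize}
\item (\textbf{neutral} type) $\lambda_0=0$ identically, and $G(v,0,\mu)=0$;
\item (\textbf{contracting} type) $\lambda_0\in(1/K,K)$, and $G(v,0,\mu)=O(v^2)$.
\end{itemize}

\begin{prop}\label{hyp}
The functions $v(T)$ and $I$ of $(T,\lambda,\kappa,v_0,\mu)$ are tame at every point.
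\end{prop}

\begin{proof}
For finite $T$, this is analytic dependence on parameters. Let $T$ be infinite. Include $\kappa$ in the tuple $\lambda$, and let $\lambda^0$ be its standard part. We prove admissibility in the variables $(T,\lambda T,v_0,\mu)$. Let $i$ be the leading index of $T$. On $D_i$ we have $\lambda\to\lambda^0$ and $\re((\lambda-\lambda^0)T)\prec\re T$. So, for each $\eps>0$, the point $(T/2,\lambda)$ eventually lies in
\[\Sigma_\eps=\{(t,\lambda):\ |\lambda-\lambda^0|<\eps,\ |\im t|<(\re t)^3,\ |\im\lambda\,\im t|<\eps\re t\}.\]
We join $0$ to $t$ by a real segment followed by a vertical one.

An \emph{exponential polynomial} is a linear combination of entries of matrices $e^{tB}$, where $B$ is triangular and its diagonal entries are integer combinations of the components of $\lambda$. The coefficients and the matrices are holomorphic for $\lambda$ near $\lambda^0$ and $(v_0,\mu)$ in a fixed polydisc. Exponential polynomials form a ring closed under $\int_0^t$.

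Let $\E$ be the ring of holomorphic functions that, for each $N$, equal an exponential polynomial plus $O(e^{-N\re t})$ on some $\Sigma_\eps$. It is closed under $\int_0^t$, since the remainder can be integrated as $\int_0^\infty-\int_t^\infty$. It is also closed under substitution of exponentially decreasing elements into analytic germs.

Let $v_-(t)$ be the solution with $e_+$ replaced by $0$. It converges exponentially to a limit $v_\infty$, which is $0$ in the contracting type. Along it, $\partial_vG$ is exponentially small. So an approximation of $v_-$ by an exponential polynomial to order $N$ gives one of $G$ to order $N+c$. By variation of constants, it gives one of $v_-$ to order $N+c/2$. Hence $v_-\in\E$. In the same way, with $t'=T-t$ and $e_-$ replaced by $0$, the solution of
\[v_+(t')=v_\infty+\int_{t'}^\infty e^{-\lambda_0(r-t')}G\,dr,\]
which exists by contraction, lies in $\E$.

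On the first half of the passage, regard $e_+(T/2)$ as an independent parameter. On the second half, do the same with $e_-(T/2)$ and $v(T/2)-v_+(T/2)$. The solution exists along our paths, and is bounded and holomorphic, when these parameters range over the polydisc of radius $e^{-\re T/(10K)}$. Their true values are exponentially smaller than this radius. So the Taylor series in these parameters are asymptotic to all orders in $e^{-\re T}$.

The Taylor coefficients solve scalar linear variational equations along $v_\pm$. They are obtained by products and quadratures from elements of $\E$, including $\exp(\pm\int\partial_vG)$. The same holds for $I$. Therefore $v(T)$ and $I$ are holomorphic and moderate on $D_i$, and they agree there, to any order, with exponential polynomials evaluated at $T/2$. Their derivatives are moderate by Cauchy's estimates.

These exponential polynomials are explicit, on a common box in $Y$. Indeed, an entry of $e^{TB/2}$ is a polynomial in $T$, the entries of $B$, and divided differences of $\exp$ at nodes of the form $\ell(z)+h(Y)$. If two nodes have different forms $\ell$, the reciprocal of their difference is explicit, and we use the recursion for divided differences. If all nodes have the same $\ell$, the divided difference is $e^\ell$ times an entire function of the $h(Y)$.

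Finally, a nonzero explicit function has a leading term at real points. So the expansions of successive approximations agree, and they define an expansion at level $i$. At the earlier levels, the expansion consists of one term.
\end{proof}

\section{Slow passages}\label{slow_sec}

Fix an integer $q\ge0$, a sign $\varsigma$, and $\delta_0>0$ small in terms of $q$. For $0<\eps_0<\delta_0$, $L>1$ and $0\le X\le L$, put
\[u=(u_+,u_-)=(e^{X-L},e^{-X}),\qquad\eps=\eps_0u_-^q.\]
Let $a,g,h$ satisfy $|a-1|,|g|,|h|\le\delta_0$, $a(0,\mu)=1$ and $g(0,0,u,\mu)=0$. A \textbf{slow passage} is given by
\begin{equation}\label{slow_eq}
\eps\frac{dv}{dX}=-\varsigma v\big(a(u,\mu)+g(v,b/v,u,\mu)\big),\qquad I=\int_0^Lh(v,b/v,u,\mu)\,dX.
\end{equation}
It starts at $X=0$ if $\varsigma=1$ and at $X=L$ otherwise, and $v_1$ denotes its final value. With $\Theta=\int_0^La\,dX/\eps$, we require one of the following:
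\begin{itemize}
\item (\textbf{annulus} type) $b=e^{-\Theta}$, and the initial value is $1$;
\item (\textbf{disc} type) $b=\eps^{12}$, the initial value is $v_0$, $h$ does not involve $b/v$, and $g=g_1(v,u,\mu)v+g_0(u,\mu)b/v$ with $g_0(0,\mu)=0$.
\end{itemize}

\begin{prop}\label{slow}
The functions $v_1$ and $I$ of $(\eps_0,L,v_0,\mu)$ are tame at every point.
\end{prop}

The proof takes up this section. Put
\[\eta=e^{-L},\qquad\eta'=\eta L,\qquad T_0=1/\eps_0,\qquad T_1=T_0e^{qL}.\]
Termwise integration gives $\Theta=T_1((1-\eta^q)/q+U)$ if $q\ge1$, and $\Theta=T_0(L+U)$ if $q=0$. Here $U(\eta,\eta',\mu)$ is analytic and $O(\delta_0)$. So $\Theta$ is tame, and we may use it as a variable in place of $\eps_0$.

If $\Theta$ is finite, the passage is analytic in its parameters. Suppose $q=0$ and $\eps_0$ is not infinitesimal. After we cut off end pieces of large finite length and rescale, the passage is hyperbolic. It is contracting in the disc type. In the annulus type it is neutral, in the variable $\log v+\varsigma X/\eps_0$ minus its initial value. So Proposition \ref{hyp} applies.

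In the remaining cases we prove admissibility in $(\Theta,L,v_0,\mu)$, with $\Xi=\{T_0\}$. Let $i_0$ be the leading index of $\Theta$. Define $i_1\ge i_0$ by $T_0\asymp z_{i_1}$, so that $i_1=m+1$ if $T_0$ is finite. Since $L\prec\Theta$, Example \ref{explicit} shows that $L$, $T_1$ and
\[x=(\eps_0,\eta,\eta',v_0,\mu)\]
are explicit, with monomials in $z_{i_0+1},\dots,z_m$. The tuple $x$ is bounded. Moreover $T_0/z_{i_1}$ is an explicit unit, and so is $T_1/z_{i_0}$ if $q\ge1$.

\subsection*{Step 1: continuation to $D_{i_0}$}
Let $\vartheta=\varsigma\int a\,dX/\eps$, measured from the start, and let $\varrho=\frac13\re\Theta\ge|\Theta|^{1/2}$. We follow the polygon with vertices $0,\varrho,\Theta-\varrho,\Theta$ in the $\vartheta$-plane.

If $q\ge1$, put $t=T_0e^{qX}=1/\eps$, so that $d\vartheta=\varsigma a\,dt/q$. As $a$ is close to $1$, the path stays in $|u_+|\le3$ and in the half-plane
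\[\HH=\{\re(te^{-\ii\pi/4})>|T_0|/2\}.\]
Between $\vartheta=\varrho/2$ and $\vartheta=\Theta-\varrho$ we have $t\succeq\varrho$.

If $q=0$, then $X$ or $L-X$ equals $\vartheta/T_0+O(\delta_0)$, and $\varrho/|T_0|\le\frac12\re L$. So $|u_\pm|\le2$ on the path. Either $|T_0|\ge|\Theta|^{1/4}$, or $\re(\varrho/T_0)\ge|\Theta|^{1/8}$ by Lemma \ref{gauges}(2).

In all cases, the forcing term $bg_0$ of the disc type is $O(|\Theta|^{-3})$ between $\varrho/2$ and $\Theta-\varrho$. The equation is contracting on the two horizontal segments. So $v\preceq|\Theta|^{-3}$ at $\varrho$, then $v\preceq|\Theta|^{-2}$ on the middle segment, and $v$ remains small on the last one. In the annulus type, $|e^{-\vartheta}|+|e^{\vartheta-\Theta}|$ has integral at most $3$ along the path, so $ve^\vartheta=1+O(\delta_0)$.

These estimates persist when the parameters move by $|\Theta|^{-C}$. Hence $v_1$ and $I$ are holomorphic on $D_{i_0}$, and all their derivatives are bounded by powers of $|\Theta|$. It remains to find their expansions at level $i_0$.

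\subsection*{Step 2: linearization}
Consider series $\sum_{n\ge0}H_nv^n+\sum_{n>0}H_{-n}(b/v)^n$, with the norm $\sup_n(1+|n|)^22^{|n|}|H_n|$. For $|b|\le1$ they form a Banach algebra, up to a constant factor in the norm. Let $\N=v\partial_v$, let $[\,\cdot\,]_0$ be the constant term, and put $\phi=a+g$. We look for series $K$ and $M$, depending on $X$ and without constant term, such that
\begin{align*}
\eps\partial_XK&=\varsigma\big(\phi(1+K+\N K)-\hat a(1+K)\big),&\hat a&=[\phi(1+K+\N K)]_0,\\
\eps\partial_XM&=q\eps M+\varsigma\phi\N M+h-\hat h,&\hat h&=[\varsigma\phi\N M+h]_0.
\end{align*}
In the disc type, these equations preserve the conditions that $K$ has only indices $n\ge-1$ and $M$ only indices $n\ge1$, and we impose them. With $H=v(1+K)$, the equations say that
\begin{equation}\label{conj}
\eps\frac{dH}{dX}=-\varsigma\hat aH,\qquad\frac{d(\eps M)}{dX}=h-\hat h
\end{equation}
along solutions of \eqref{slow_eq}. Note that $\hat a=a+b\tilde a$, where $\tilde a$ is holomorphic in all its arguments.

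Give $\kk=(K,M)$ the norm of $\N\kk$. The system takes the form
\begin{equation}\label{ksys}
\eps\,d\kk/dX=\varsigma\N\big(\kk+\G(\kk,u)\big).
\end{equation}
Here $\G$ is holomorphic, also in the parameters, and is $O(\delta_0)$ for $\|\kk\|<1$ and $|u_\pm|<6$.

Consider a line in the fast time $\int dX/\eps$, with real parameter $r$ and unit direction $e$, where $|\re e|\ge1/5$. A bounded solution of \eqref{ksys} on it is a fixed point of the map that convolves the $n$th coefficient of $\G$ with a one-sided kernel of modulus $|n|e^{-|nr\re e|}$. This kernel has integral $1/|\re e|$, so the map is a contraction. It remains one in norms with slowly varying polynomial or exponential weights. This has two consequences.
\begin{itemize}
\item[(a)] There is a unique small bounded solution, also when $\G$ is multiplied by a cutoff. It is smooth in any parameter for which the derivatives of the right side grow polynomially in $r$.
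\item[(b)] Two small solutions that satisfy \eqref{ksys} up to $O(e^{-cr_0})$ on $|r|\le r_0$ differ by $O(e^{-c'r_0})$ at $r=0$. The same bound holds for polynomially bounded solutions of the linearized equation.
\end{itemize}
Where the cutoff equals $1$, the antiholomorphic derivatives of a solution solve the linearized equation. So does the derivative with respect to moving the cutoff along the line. Thus (b) bounds these and, inductively, their derivatives. We use two solutions.

\emph{The local solution.} For $|u_\pm|\le4$, follow the flow $\dot u_\pm=\pm\eps u_\pm$ in real time $r$. Cut $\G$ off by a function of $|\eps r|^2$ with small support, where $\eps$ is taken at $r=0$. Let $\kk^\loc(u)$ be the value of the solution at $r=0$. It is smooth in $u$ and all parameters, including complex $\eps_0$ near $0$. It is holomorphic and solves \eqref{ksys} up to errors $O(e^{-c/|\eps|})$.

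\emph{The lateral solution.} If $q\ge1$, let $-0.1<\arg T_0<\pi/2+0.1$. On the lines in $\HH$ parallel to its boundary, cut $\G$ off between $|u_+|=4$ and $|u_+|=5$. The resulting $\kk^\lat$ is smooth in $t$ and the parameters, including $\eta=0$, with derivatives polynomially bounded in $t$. For $|u_+|\le3$, it is holomorphic up to $O(e^{-c|T_1|})$.

If $q=0$, let $1/4\le\arg T_0\le2$, and solve on the vertical lines of the $X$-plane without a cutoff. Then $\kk^\lat$ is a holomorphic function of $u$ and the parameters. In both cases, (b) gives $\kk^\lat-\kk^\loc\preceq e^{-c/|\eps|}$.

\subsection*{Step 3: slow integrals}
Let $\psi$ be a holomorphic function of $\kk$, $u$ and the parameters. Evaluate it on $\kk^\loc$, and put
\[\psi_0(X)=\frac1{2\pi}\int_0^{2\pi}\psi(X+\ii r)\,dr,\qquad\psi_1(X)=\frac\ii{2\pi}\int_0^{2\pi}(r-\pi)\psi(X+\ii r)\,dr.\]
Up to $O(e^{-c/|\eps|})$, we have $d\psi_0=0$ and $d\psi_1=(\psi-\psi_0)\,dX$. The functions
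\[R^\loc=\psi_0(L),\qquad J^\loc=\psi_1(L)-\psi_1(0)\]
are integrals over the circles $|u_\pm|=1$. So they are smooth in $\eps_0$ near $0$ and in $|\eta|<1/2$, and holomorphic up to $O(e^{-c|T_0|})$.

If $q=0$, the same formulas with $\kk^\lat$ define holomorphic functions $R^\lat$ and $J^\lat$. If $q\ge1$, put $R^\lat=R^\loc$, $X_1=-\log|\eta|$ and
\[J^\lat=\psi_1(L)-\psi_1(X_1)+\int_0^{X_1}\big(\psi(\kk^\lat)-R^\lat\big)\,dX.\]
This is single-valued for $\eta\ne0$. Its derivatives with respect to $X_1$ are $O(e^{-c|T_1|})$, so all derivatives of $\db J^\lat$ satisfy the same bound. They therefore extend by zero to $\eta=0$. Integrating the errors of Step 2 gives $J^\lat-J^\loc\preceq e^{-c|T_0|}$, so $J^\lat$ is bounded. By the Cauchy--Pompeiu formula in $\eta$, it is smooth at $\eta=0$, with derivatives polynomially bounded in $T_0$.

Stokes' formula now gives, along the path of Step 1,
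\begin{equation}\label{slowint}
\int_0^L\psi(\kk^\lat)\,dX=J^\lat+R^\lat L.
\end{equation}
This is exact if $q=0$, and holds up to $O(e^{-c|\Theta|})$ if $q\ge1$. The identities in the next step are meant in the same sense.

\subsection*{Step 4: the expansion at level $i_0$}
Put $E=T_1e^{-\Theta}$, so that $e^{-\Theta}=\eps_0\eta^qE$. By \eqref{conj},
\begin{equation}\label{formula}
H_{\rm end}=e^{-\Theta-V}H_{\rm start},\qquad I=[\eps M]_0^L+\int_0^L\hat h\,dX,\qquad\text{where }V=\int_0^L\frac{b\tilde a}\eps\,dX.
\end{equation}
We evaluate both integrals by \eqref{slowint}.

In the annulus type, $b/\eps=Eu_+^q$, so $V=E(J+RL)$. In the disc type, $V=J+RL$ with $\psi=\eps^{11}\tilde a$, and $R$ vanishes at $\eta=0$. This is clear for $q\ge1$. For $q=0$, that value of $R$ is the value of $\psi$ at $u=0$, where $g_0$, $K_{-1}$ and $\tilde a$ vanish. So in the disc type we replace $RL$ by $\eta'\int_0^1(\partial_\eta R)(r\eta)\,dr$.

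We solve the first equation of \eqref{formula} by the implicit function theorem. In the disc type the unknown is $v_1$. In the annulus type it is $v_1e^\Theta$, after dividing by $e^{-\Theta}$. We obtain
\begin{equation}\label{Psi}
(v_1,I)=\Psi(E,L,x)=\sum_{n\ge0}E^n\sum_{j\le n+1}L^j\,\Phi_{n,j}^\lat(x),
\end{equation}
where $\Psi$ is holomorphic in $E$ and $O(L)$ for $|E|\le c/|L|$. Each $\Phi^\lat_{n,j}$ is a holomorphic function of $x$, the end values of $\kk$, the quantities of Step 3, and finitely many of their derivatives in the parameter $b$. (If $q\ge1$, we use $\kk^\loc$ at the end $X=L$.) The same formulas with the local data define functions $\Phi^\loc_{n,j}$. Steps 2 and 3 give the following, with all derivatives.
\begin{itemize}
\item[(L1)] $\Phi^\loc$ is smooth near $\eps_0=0$, and $\db\Phi^\loc\preceq e^{-c|T_0|}$.
\item[(L2)] $\Phi^\lat$ is smooth in its sector and polynomially bounded in $T_0$. It is holomorphic if $q=0$, and $\db\Phi^\lat\preceq e^{-c|T_1|}$ if $q\ge1$.
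\item[(L3)] $\Phi^\lat-\Phi^\loc\preceq e^{-c|T_0|}$ near $\arg T_0=\pi/2$.
\end{itemize}

If $q=0$, we also need small values of $\arg T_0$. Let $0<\gamma\le1/4$, $\gamma\le\arg T_0\le1/2$ and $\Delta=2\log(1/\gamma)$. Cut off the real segments of length $\Delta$ at both ends of the passage. The equation is contracting along them, so these two passages are holomorphic in $(E,x)$.

On the middle part we have $|u_\pm|\le\gamma^2$ and $|v|\le\gamma$, and also $|b/v|\le\gamma$ in the annulus type. After we rescale $v$, and in that type $b/v$, by $\gamma$, the system \eqref{ksys} has $\G=O(\delta_0\gamma)$. (We also multiply $h$ by $\gamma$, which is harmless by linearity.) This compensates for the factor $1/|\re e|\preceq1/\gamma$. So the lateral construction applies to the middle part.

Composing the three passages gives a function $\Psi$ that is holomorphic and $O(|L|+\Delta)$ for
\[|\eta|,|\eta'|\le\gamma^{10},\qquad|E|\le e^{-C|T_0|\Delta}/|L|.\]
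For $\arg T_0\ge1/4$ it agrees with the previous $\Psi$, by \eqref{conj} and the uniqueness in (a). So it is the analytic continuation of that function. In this range, (L2) holds with the bound $e^{C|T_0|\log(1/\gamma)}$.

We check that this suffices. Let $i_0<i\le i_1$, take a point of $B_i$ at which $\arg T_0\le1/2$, and let $\gamma=\frac12\arg T_0$. Then $L$ is infinite, say $L\asymp z_j$, and $1/\gamma\preceq W_{i_0}/W_{i_1}\preceq W_j\preceq\log^2|L|$. So $\eta,\eta'\prec\gamma^{10}$ if $i\le j$. Moreover, by Lemma \ref{gauges}(2) and the bound $\theta_n/\theta_{n+1}\preceq(\rho_n^0)^2$,
\begin{equation}\label{poles}
|T_0|\log(1/\gamma)\preceq\theta_{i_1}^{-1/2}\re z_{i_1}\preceq\theta_i^{-1/2}\re z_i\asymp\beta_i.
\end{equation}
In particular, $|T_0|\Delta\prec\re\Theta$ on $S_{i_0}(1)$. So $E$ is in the required range there, and the path of Step 1 can be deformed, through contracting directions, to pass through $\Delta$ and $L-\Delta$.

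Thus \eqref{Psi} holds on the edges of $D_{i_0}$ in all cases. An error $e^{-c|\Theta|}$ is $O(e^{-N\re\Theta})$ there for every $N$. So \eqref{Psi} is an expansion at level $i_0$, provided that the functions $\Phi^\lat_{n,j}(x)$ lie in $\A_{i_0+1}$.

\subsection*{Step 5: the later levels}
For $i>i_0$, let $x^{[i]}$ be obtained from $x$ by replacing with $0$ all small monomials whose leading index is less than $i$. Thus $x^{[i_0+1]}=x$. The difference $x^{[i]}-x^{[i+1]}$ has an expansion at level $i$ with positive exponents and explicit coefficients. Let $\Phi$ be any holomorphic partial derivative of one of the $\Phi_{n,j}$, and put
\[\Phi_{[i]}=\Phi^\lat(x^{[i]})\quad\text{for }i\le i_1,\qquad\Phi_{[i]}=\Phi^\loc(x^{[i]})\quad\text{for }i>i_1.\]
We claim that $\Phi_{[i]}\in\A_i$.

It is defined on $B_i$ and has moderate derivatives, by (L1), (L2) and \eqref{poles}. At $x^{[i]}$, each of the errors $e^{-c|T_0|}$ and $e^{-c|T_1|}$ that occurs is either zero or is $O(e^{-c|z_j|})$, for an index $j\in\{i_0,i_1\}$ as in Lemma \ref{gauges}(4). So it is negligible. At level $m+1$ these errors vanish, so $\Phi_{[m+1]}$ is analytic in $Y$, on a box independent of $\Phi$.

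Taylor's formula at $x^{[i+1]}$ gives the expansion of $\Phi_{[i]}$, since the antiholomorphic terms are negligible at level $i+1$. If $i=i_1$, we first replace $\Phi^\lat$ by $\Phi^\loc$, using (L3); if $i_1=i_0$, we do so already in \eqref{Psi}. The claim follows by descending induction. This proves Proposition \ref{slow}.\qed

\section{Proof of the Definability Theorem}\label{red_sec}

By Corollary \ref{omin}, the end values and integrals of hyperbolic and slow passages are definable. Let $F(\mu,x,y)$ and $h(\mu,x,y)$ be subanalytic on a set with open fibers, with $F_\mu$ of class $C^1$ and $h_\mu$ continuous. An \textbf{arc} is the graph of a map $x\mapsto(y(x),\int_{x_0}^xh\,dx)$ on a compact interval, where $dy/dx=F$.

\begin{prop}\label{arcs}
All arcs belong to one definable family.
\end{prop}

This implies Theorem \ref{def_thm}. Indeed, the members of a definable family that are arcs form a definable subfamily. We apply this to $F=\xi_2/\xi_1$ on $\{\xi_1\ne0\}$, with the integrands $1/\xi_1$ and $h/\xi_1$. We do the same with the coordinates exchanged, and we concatenate $N$ graphs.

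We use the preparation theorem of Parusi\'nski \cite{P} and Lion and Rolin \cite{LR}.

\begin{fact}
Given finitely many subanalytic functions of $(b,x)$, there is a finite subanalytic partition on each piece of which they all have the form
\[c(b)\,|x-\theta(b)|^r\,U\big(c'(b),\ c_+(b)|x-\theta(b)|^{1/N},\ c_-(b)|x-\theta(b)|^{-1/N}\big).\]
Here $r$ is rational, the center $\theta$ is common to all the functions, and $\theta,c,c',c_\pm$ are subanalytic. The arguments of $U$ are bounded, and $U$ is analytic and nonzero near the closure of their range.
\end{fact}

Let $K$ be a definably closed subfield of $\RR^*$ for the subanalytic language, and let $x\notin K$. Call $x$ \textbf{long} over $K$ if, for some $\theta\in K$, the difference $x-\theta$ is not $\asymp$ any element of $K$. Otherwise call $x$ \textbf{short}. Below, a \textbf{unit} is a convergent power series with nonzero constant term, evaluated at infinitesimals; infinitesimal constants are always allowed as arguments. Finitely many elements of the definable closure $K\langle x\rangle$ can be written as follows, with constants $c,c_\pm\in K$.
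\begin{itemize}
\item If $x$ is long, put $X=\log|x-\theta|$. Each element is $ce^{rX}$ times a unit in the quantities $c_\pm e^{\pm X/N}$.
\item If $x$ is short, there is an infinitesimal $X=(x-\theta)/e$, with $\theta,e\in K$, such that each element is $c$ times a unit in $X$.
\end{itemize}
Indeed, let $\theta'$ be the center given by the Fact. In the short case, $x-\theta'=e(1+X)$. In the long case, $x-\theta'$ is asymptotic to $x-\theta$ or to $\theta-\theta'$. In both cases we expand the powers.

\begin{proof}[Proof of Proposition \ref{arcs}]
By saturation, it suffices to show that every nonstandard arc is definable in $\Rtr^*$. Fix its parameter, and let $K$ be the subanalytic definable closure of that parameter. We shall prove the following.
\begin{itemize}
\item[$(\ast)$] Every point $(x,y)$ with $x\notin K$ and $y\notin K\langle x\rangle$ has a neighborhood, subanalytic over $K$, whose arcs belong to one definable family.
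\end{itemize}
Assume $(\ast)$. By saturation, finitely many such neighborhoods cover the domain, up to a set of dimension at most one. Take a compatible $C^1$ cell decomposition such that $\theta'-F(x,\theta)$ has constant sign on each cell $y=\theta(x)$. Over the base of such a cell, a solution meets it at most once or lies in it. So every arc splits into finitely many pieces, each lying in one cell. The pieces in open cells are definable by $(\ast)$. The others involve only integrals of subanalytic functions, which are definable in $\Ranexp$ by \cite{CLR}.

We now prove $(\ast)$. Subanalytic identities and inequalities over $K$ that hold at $(x,y)$ hold on such a neighborhood. So we may assume that the infinitesimals occurring below stay smaller than any prescribed positive real numbers. After rescaling, this gives the radius and smallness conditions of Sections \ref{hyp_sec} and \ref{slow_sec}.

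Let $X$ be the coordinate attached to $x$, and rewrite $F$ and $h$ with respect to $dX$. In this proof, a \emph{monomial} is $ce^{rX+r'Y}$, with $c\in K$ and rational exponents, in those coordinates that are logarithmic. An equation is \emph{regular} if it is analytic in bounded quantities and is solved over a bounded interval. Its arcs are then definable in $\Ranexp$. In every case below, $h$ is a monomial times a unit.

\emph{Case A: $y$ is long over $K\langle x\rangle$.} Let $Y=\log|y-\theta(x)|$. Preparing first in $y$ and then in $x$, we get $dY/dX=mU$. Here $m$ is a monomial, and $U$ is a unit in monomials and, if $x$ is short, in $X$. If $x$ is short and $m$ is finite, the equation is regular.

Suppose $x$ is long and $m\asymp1$. Then $m$ is constant, and we normalize $U$ to be $1$ when its nonconstant arguments vanish. If the standard part of $m$ is irrational, put $t=X-X_0$ and $v=Y-Y_0-mt$, where $(X_0,Y_0)$ starts the arc. Each nonconstant infinitesimal monomial is a small constant times $e^{r'v}$ times $e^{-\lambda t}$ or $e^{-\lambda(T-t)}$, with $\lambda\asymp1$. So we have a neutral hyperbolic passage. If the standard part is a rational number $r$, replace $Y$ by $Y-rX$ and prepare again. The new $m$ is infinitesimal.

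After exchanging $X$ and $Y$ if necessary, we are left with $dX/dY=mU$, where $m$ is infinitesimal. If $m$ is zero or involves $Y$, this is a neutral hyperbolic passage with $v=X-X_0$. Otherwise, it has the form
\begin{equation}\label{annulus}
\eps(X)\,dY/dX=U,
\end{equation}
where $\eps$ is an infinitesimal monomial. We treat this equation below.

\emph{Case B: $y$ is short over $K\langle x\rangle$.} Let $\kappa_0$ be the standard part of $\partial_yF$ if $x$ is long and this number is finite, and $0$ otherwise. Prepare $\partial_yF-\kappa_0$ and $h$ in an infinitesimal variable $v=(y-\theta(x))/e(x)$. We may take $e$ to be a monomial. Then $\partial_v(dv/dX)=\partial_yF-\kappa$ for a rational $\kappa$, which is $0$ if $x$ is short. Whether or not $\kappa=\kappa_0$, this is a function of $x$ times a unit. Hence
\[dv/dX=m_0U_0+m_1vU_1,\]
with monomials $m_0,m_1$ in $X$, and $U_0$ independent of $v$.

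If $m_0\succeq\max(1,|m_1|)$, the equation for $dX/dv$ is regular. If $m_1$ is infinite and $m_0\prec m_1$, put $\eps=1/|m_1|$. Subtract from $v$ the formal solution in powers of $\eps$, truncated after order $12$; its coefficients are analytic. This gives
\begin{equation}\label{disc}
\eps(X)\,dv/dX=vU+\eps^{13}g_0,
\end{equation}
with $g_0$ analytic and independent of $v$. If $x$ is long and $\eps$ is constant, $g_0$ vanishes when the nonconstant monomials do, since the formal solution is then an equilibrium.

It remains to treat infinitesimal $m_0$ and finite $m_1$. If $x$ is short, the equation is regular, so let $x$ be long. If $m_1\asymp1$, we translate $v$ by a constant and reverse time if necessary, and we get a contracting hyperbolic passage. Otherwise let $m$ be the larger of $m_0,m_1$. If $m$ is zero or nonconstant, we have a neutral hyperbolic passage. If $m$ is constant and $m_0\asymp m$, then $m\,dX/dv$ is a unit. This has the form \eqref{annulus}, with the short variable $v$ in the role of $X$.

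Finally, let $m=m_1$ be constant and $m_0\prec m$. Up to a constant factor in $m$, the equation is $dv/dX=m(v+G(v,u_+,u_-))$. Here $u_\pm=c_\pm e^{\pm X/N}$, and $G$ and $\partial_vG$ vanish at the origin. The operator $m(d/dX-m)^{-1}$ multiplies $u_+^ju_-^k$ by $m/((j-k)/N-m)$. This is analytic in small $m$ and bounded by $1$. A contraction in the space of absolutely convergent power series therefore gives an analytic solution $v=\phi(u_+,u_-)$. With $Y=\log|v-\phi|$, the quantity $m\,dX/dY$ is a unit in $e^Y,u_+,u_-$. This is again of the form \eqref{annulus}.

\emph{Reduction of \eqref{annulus} and \eqref{disc} to slow passages.} In \eqref{annulus}, take roots of the infinitesimal monomials involving $Y$, so that their $Y$-exponents are $\pm1/N$. Let $v$ and $v'$ be the largest ones with exponents $1/N$ and $-1/N$, respectively. We may assume that $v$ exists, and we put $v'=0$ if there is no monomial of the second kind. Then $\eps\,d\log v/dX$ is a unit in $v$, $v'$ and infinitesimals depending only on $X$.

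Along an arc, $\log(vv')$ varies by an arbitrarily small fraction of the variation of $\log v$. Cut the arc where $\log v$ has completed half of its variation. On the half where $v$ is larger, $b_*/v$ is still small, where $b_*=\max vv'$. On the other half we exchange $v$ and $v'$. (If $v'=0$, no cut is needed.) Thus we may replace $v'$ by $b_*/v$ times a monomial in $X$ bounded by $1$. Rescale $v$ to start at $1$. Its final value is $\asymp e^{-\Theta}$, so $b_*/v$ becomes a small parameter times $e^{-\Theta}/v$. Negative powers of $v$ in $h$ are also constants times powers of $e^{-\Theta}/v$.

If $X$ is logarithmic, rescale and orient it so that all exponents are integers and $\eps=ce^{-qX}$ with $q\ge0$. On an arc of $X$-length $L>1$, each monomial in $X$ is its extreme value times a power of $u_+$ or $u_-$. After absorbing a constant into $\eps$, equation \eqref{annulus} is a slow passage of annulus type, and \eqref{disc} is one of disc type.

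If $L\le1$ or $X$ is short, subdivide so that the $X$-length is small. Substitute $X=X_0+L'(u_+-e^{-2})$, where now $u_+=e^{\tilde X-2}$ and $0\le\tilde X\le2$. Then $\eps\,d/dX=(e^2\eps/L')\,u_-\,d/d\tilde X$. If $e^2\eps(X_0)/L'$ is small, we have a slow passage with $q=1$ and $L=2$. Otherwise the equation is regular. This proves $(\ast)$.
\end{proof}

\section{Concluding remarks}

The germs at $+\infty$ of unary functions definable in $\Rtr$ form a Hardy field closed under composition. It contains the almost regular germs, the $\log$-$\exp$-analytic germs, and the return maps and return times of polycycles. We do not claim that it is a quasianalytic asymptotic algebra in the sense of \cite{GKS}. The Separation Theorem provides leading terms, but it does not realize arbitrary truncations of an expansion by real functions.

The proof gives no effective bounds, since both the Finiteness Theorem and Proposition \ref{arcs} rely on compactness. We also do not know whether $\Rtr$ is model complete in a natural language.

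Finally, subanalyticity of the vector field is used only for the preparation in Section \ref{red_sec}. It is natural to ask whether Theorem \ref{def_thm} holds for vector fields definable in $\Ranexp$. By Corollary \ref{omin}, it would suffice to reduce their passages to tame functions.

\end{document}
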